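\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz}

\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathfrak{B}}
\DeclareMathOperator{\pa}{pa}
\DeclareMathOperator{\fa}{fa}
\DeclareMathOperator*{\essinf}{ess\,inf}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\newtheorem{rmk}[lem]{Remark}
\newtheorem{exm}[lem]{Example}

\title{Variation independent parameterizations of\\
nested Markov models on general state-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The nested Markov model describes equality constraints on the observed
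margin of a DAG model with latent variables. Evans and Richardson
parameterized it for finite state-spaces. We parameterize its positive
densities for every graph and arbitrary state-spaces. A rescaling then
makes the parameters variation independent. The resulting map is
real-analytic for discrete, continuous or mixed variables with H\"older
densities, and locally bi-Lipschitz for densities that are just bounded
away from zero and infinity. As applications, we find the semiparametric
tangent space at such densities for any number of Verma constraints, and
prove the quasiprobability conjecture of Becsi and Hoban for positive
distributions.
\end{abstract}

\section{Introduction}

When some variables in a directed acyclic graph (DAG) model are hidden,
the others obey conditional independences and also further equalities,
known as Verma constraints \citep{robins86,tian02}. The nested Markov
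model \citep{rers23} is defined by these restrictions. For finite
state-spaces, \citet{er19} gave it a smooth and identifiable
parameterization. Their construction does not cover continuous variables,
and its parameters are tied together by polynomial inequalities. This
paper removes both limitations.

\begin{figure}[h]
\begin{center}
\begin{tikzpicture}[>=stealth,
  rv/.style={circle,draw,thick,minimum size=7mm}]
\foreach \i in {1,2,3,4} \node[rv] (\i) at (1.8*\i,0) {\i};
\node[rv] (5) at (5.4,1.3) {5};
\foreach \i/\j in {1/2,2/3,3/4} \draw[->,very thick,blue] (\i)--(\j);
\foreach \i in {2,4} \draw[<->,very thick,red] (\i)--(5);
\end{tikzpicture}
\caption{A mixed graph. Bidirected edges stand for latent common causes.}
\label{fig:run}
\end{center}
\end{figure}

\begin{exm}\label{exm:run}
Let the variables in Figure \ref{fig:run} take values in any measurable
spaces, and take densities with respect to a product of probability
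measures $\mu_v$. As well as several conditional independences, the
nested model requires that
\[
\int p(x_2\,|\,x_1)\,p(x_4,x_5\,|\,x_1,x_2,x_3)\,d\mu_2(x_2)
\]
be free of $x_1$. We will see that a positive density meets all these
requirements if and only if
\begin{equation}\label{eqn:exm}
p=f_1f_3\,\bigl(f_2f_4f_5+f_4\kappa_{25}+f_2\kappa_{45}+\kappa_{245}\bigr),
\qquad f_v\equiv1+\kappa_v,
\end{equation}
where each $\kappa_S$ is a function of the variables in $S$ and their
parents, and integrates to zero over each $x_v$ with $v\in S$. These
eight functions are determined by $p$.

They are not free, because $p$ must be positive. However, the conditional
density of $X_5$ given the other variables is
\[
1+\kappa_5+\kappa_{25}/f_2+\kappa_{45}/f_4+\kappa_{245}/(f_2f_4),
\]
which is affine in the four parameters that involve vertex 5. Suppose
$f_2$ and $f_4$ are bounded away from zero. Choose any bounded functions
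$\eta_5,\eta_{25},\eta_{45},\eta_{245}$ of the same form as these
parameters, and put
$\xi=\eta_5+\eta_{25}/f_2+\eta_{45}/f_4+\eta_{245}/(f_2f_4)$. Then
$\kappa_S=\eta_S/(1-\essinf\xi)$ always gives a positive conditional
density. Treating each vertex in this way leads to unconstrained
parameters.
\end{exm}

\subsection{Earlier Work and the Present Contribution}

The closest result is Theorem 5.4 of \citet{er19}, together with its
consequence that the positive discrete nested model is a curved
exponential family. \citet{serr13} gave a log-linear parameterization of
the same model, and noted that both parameterizations are variation
dependent for the graph in Figure \ref{fig:run}. Even among conditional
independence models, some have no variation independent marginal
log-linear parameterization \citep{er13}. For continuous variables,
\citet{ser18} treated the Gaussian case. \citet{ngl26} identify the lack
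of a general parameterization as an obstacle to efficiency theory. Our
two main results hold for every graph.

\begin{itemize}
\item Theorem \ref{thm:main} gives an identifiable polynomial
parameterization of all positive densities in the nested model. The
state-spaces are arbitrary, and the densities need not be bounded or
continuous.
\item Theorem \ref{thm:vi} gives parameters that range over an entire
Banach space, for densities bounded away from zero and infinity. For
H\"older densities this parameterization is real-analytic. In particular
the positive discrete model is analytically diffeomorphic to a Euclidean
space. To our knowledge this is new even for binary variables.
\end{itemize}

There are two applications. The first concerns the tangent space of the
model. This space, or its orthocomplement, has been described for
mb-shielded graphs \citep{bns22}, for conditional independence models
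\citep{ps26}, for finite state-spaces \citep{wei26}, and for a single
Verma constraint \citep{ngl26}. The last of these papers leaves the case
of several constraints open. Theorem \ref{thm:tangent} solves it for every
graph, at any density bounded away from zero and infinity.

The second concerns latent variables. \citet{evans18} proved that the
discrete latent variable model has the same dimension as the nested model.
\citet{bh26} conjectured that the two are equal if latent variables may
have negative probabilities, and proved this for tree-structured networks
with no directed edges between observed variables. Theorem
\ref{thm:latent} proves it for positive distributions on every graph.

All our theorems concern positive densities. Appendix \ref{sec:zeros}
shows that this condition cannot simply be dropped, either here or in the
finite-state theorem.

Sections \ref{sec:graphs} and \ref{sec:nested} define the graphs and the
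model. Section \ref{sec:pack} introduces the sums on which the
parameterization is based, Section \ref{sec:param} proves the main
results, and Section \ref{sec:app} contains the applications.

\section{Conditional Mixed Graphs}\label{sec:graphs}

\begin{dfn}
A \emph{conditional acyclic directed mixed graph} (CADMG) $\G$ has
disjoint finite sets $V$ of \emph{random} and $W$ of \emph{fixed}
vertices. Its directed edges point from $V\cup W$ into $V$ and form no
directed cycle. Its bidirected edges join distinct elements of $V$.

For $R\subseteq V$, let $\pa(R)$ be the set of parents of elements of $R$,
and let $\fa(R)\equiv R\cup\pa(R)$. A \emph{sink} of $R$ is an element of
$R$ with no child in $R$, and $H(R)$ is the set of sinks. The
\emph{districts} of $R$ are its connected components under the bidirected
edges that have both endpoints in $R$.
\end{dfn}

We fix $\G$ throughout, and label $V=\{1,\ldots,n\}$ so that parents come
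before their children. Write $R_{\le v}\equiv\{w\in R:w\le v\}$, and
define $R_{<v}$, $R_{\ge v}$ and $R_{>v}$ in the same way. The largest
element of a set is always one of its sinks.

\begin{dfn}
A \emph{step} from $R$ either deletes one sink of $R$ or, if $R$ has at
least two districts, replaces $R$ by one of them. A \emph{route} is a
finite, possibly empty, sequence of steps. A set is \emph{reachable} if
some route from $V$ ends at it.
\end{dfn}

These are the reachable sets of \citet{er19}, since one can pass to any
ancestral subset by deleting sinks one at a time.

\section{Nested Markov Property}\label{sec:nested}

For each $v\in V\cup W$ let $(\X_v,\mu_v)$ be a probability space, and let
$\mu$ be the product measure. All functions are real-valued and measurable
on the product space. Equalities, inequalities and statements that a
function depends only on certain coordinates are meant $\mu$-almost
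everywhere.

Let $E_Af$ denote the integral of $f$ over $x_A$. Writing $E_Af$ includes
the assertion that this integral converges absolutely for almost all
values of the other coordinates. If $g$ does not depend on $x_v$ then
$E_v(gf)=gE_vf$. A \emph{kernel for $R$} is a function $q>0$ that depends
only on $x_{\fa(R)}$ and has $E_Rq=1$.

The following is the recursive factorization of
\citet[Definition 3.3]{er19}, stated for positive densities.

\begin{dfn}\label{dfn:model}
Let $\M(\emptyset)\equiv\{1\}$. For non-empty $R\subseteq V$, let $\M(R)$
be the set of kernels $q$ for $R$ such that:
\begin{enumerate}[(i)]
\item if $R$ has districts $D_1,\ldots,D_k$ with $k\ge2$, then
$q=\prod_ir_i$ for some $r_i\in\M(D_i)$;
\item $E_aq\in\M(R\setminus\{a\})$ for every sink $a$ of $R$.
\end{enumerate}
The (positive) \emph{nested Markov model} is $\M\equiv\M(V)$.
\end{dfn}

\begin{rmk}\label{rmk:measure}
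Replacing each $\mu_v$ by an equivalent $\sigma$-finite measure multiplies
kernels for $R$ by a fixed product $\prod_{v\in R}g_v(x_v)$, and this
preserves (i) and (ii). Densities with respect to Lebesgue or counting
measure are therefore covered.
\end{rmk}

\subsection{Coherent Families of Kernels}

Each step $\sigma$ from $R$ has an associated operation on positive
functions:
\begin{equation}\label{eqn:step}
\Phi_\sigma(q)\equiv
\begin{cases}
E_aq&\text{if $\sigma$ deletes the sink $a$,}\\[1mm]
\displaystyle\prod_{v\in D}\frac{E_{R_{>v}}q}{E_{R_{\ge v}}q}
&\text{if $\sigma$ selects the district $D$.}
\end{cases}
\end{equation}
The second case is the g-formula \citep{robins86,tian02}. For a route
$\pi$, let $\Phi_\pi$ be the composition of the operations along it.

\begin{dfn}
A family of real functions $(Q_A:A\subseteq V)$ is \emph{coherent} if:
\begin{enumerate}[(C1)]
\item $Q_\emptyset=1$, and $Q_A$ depends only on $x_{\fa(A)}$;
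\item $E_aQ_A=Q_{A\setminus\{a\}}$ whenever $a$ is a sink of $A$;
\item $Q_{A\cup B}=Q_AQ_B$ whenever $A$ and $B$ are disjoint and no
bidirected edge joins them.
\end{enumerate}
\end{dfn}

The functions may take negative values, but positivity is inherited along
routes.

\begin{prop}\label{prop:coh}
Let $(Q_A)$ be coherent and suppose that $Q_R>0$. Then
$Q_{R'}=\Phi_\pi(Q_R)>0$ for every route $\pi$ from $R$ to a set $R'$.
Moreover $Q_R\in\M(R)$.
\end{prop}

\begin{proof}
For the first claim it is enough to consider one step. Deletion of a sink
is covered by (C2). Deleting vertices in decreasing order and using
Tonelli's theorem therefore gives
\[
E_{R_{>v}}Q_R=Q_{R_{\le v}}>0,\qquad
E_{R_{\ge v}}Q_R=Q_{R_{<v}}>0,\qquad E_RQ_R=1.
\]
Now let $D$ be a district of $R$, take $v\in D$, and put
$C=(R\setminus D)_{<v}$. By (C3),
\[
0<\frac{Q_{R_{\le v}}}{Q_{R_{<v}}}
=\frac{Q_{D_{\le v}}Q_C}{Q_{D_{<v}}Q_C}
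=\frac{Q_{D_{\le v}}}{Q_{D_{<v}}}.
\]
The product of these ratios over $v\in D$ telescopes to $Q_D$, which
proves the first claim.

Thus $Q_R$ is a kernel for $R$, and by induction on $|R|$ we have
$Q_{R'}\in\M(R')$ for every step from $R$ to $R'$. Conditions (i) and (ii)
now follow from (C3) and (C2).
\end{proof}

\section{Intrinsic Sets and Packings}\label{sec:pack}

\begin{dfn}
A set $S$ is \emph{intrinsic} if it is reachable and has exactly one
district. Its \emph{head} is $H(S)$ and its \emph{tail} is
$T(S)\equiv\pa(S)=\fa(S)\setminus H(S)$. The collection of intrinsic sets
is denoted $\I$.
\end{dfn}

We need only one graphical fact. It is essentially Lemma 4.9 of
\citet{er19}.

\begin{lem}\label{lem:route}
If $S\in\I$ and $S\subseteq R\subseteq V$, then there is a route from $R$
to $S$. If in addition $R$ has one district and $S\ne R$, then some sink
of $R$ lies outside $S$.
\end{lem}

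\begin{proof}
Let $V=R_0,\ldots,R_l=S$ be a route, and put $R_0'=R$. If step $i$ deletes
$a$, let $R_i'=R'_{i-1}\setminus\{a\}$. Otherwise let $R_i'$ be the
district of $R'_{i-1}$ that contains $S$. By induction
$S\subseteq R_i'\subseteq R_i$; in the second case this holds because
$R_i'$ is a bidirected-connected subset of $R_{i-1}$ containing $S$. A
sink of $R_{i-1}$ that lies in $R'_{i-1}$ is a sink of $R'_{i-1}$, so each
move is either a step or does nothing. This gives a route from $R$ to
$R_l'=S$. If $R\neq S$ has one district, its first step must delete a
sink.
\end{proof}

\subsection{Packings}

\begin{dfn}
For $S\in\I$, let $\K_S$ be the vector space of functions $\kappa_S$ that
depend only on $x_{\fa(S)}$ and satisfy $E_h\kappa_S=0$ for every
$h\in H(S)$. Let $\K(R)\equiv\prod_{S\in\I,\,S\subseteq R}\K_S$.

A \emph{packing} of $A\subseteq V$ is a collection of pairwise disjoint
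intrinsic sets contained in $A$. It need not cover $A$. For
$\kappa\in\K(V)$ define
\begin{equation}\label{eqn:Z}
Z_A(\kappa)\equiv\sum_{\text{packings }\mathcal P\text{ of }A}\;
\prod_{S\in\mathcal P}\kappa_S,
\end{equation}
where the empty packing contributes 1.
\end{dfn}

We regard $\K(R)$ as a subspace of $\K(V)$ by setting the other components
to zero, and omit the argument $\kappa$ when it is clear. Sums over $S$
always range over intrinsic sets.

\begin{exm}
The intrinsic sets in Figure \ref{fig:run} are the five singletons,
$\{2,5\}$, $\{4,5\}$ and $\{2,4,5\}$. Each is its own head, and $Z_V$ is
the expression in (\ref{eqn:exm}). For the graph with edges
$1\to2\to3$ and $2\leftrightarrow3$, the intrinsic sets are $\{1\}$,
$\{2\}$ and $\{2,3\}$, so
$Z_V=(1+\kappa_1)(1+\kappa_2+\kappa_{23})$. Here the head of $\{2,3\}$ is
$\{3\}$, so $\kappa_{23}$ need integrate to zero only over $x_3$.
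\end{exm}

\begin{lem}\label{lem:coh}
For every $\kappa\in\K(V)$ the family $(Z_A)$ is coherent, and for
$a\in A$,
\begin{equation}\label{eqn:rec}
Z_A=Z_{A\setminus\{a\}}+\sum_{S:\,a\in S\subseteq A}\kappa_SZ_{A\setminus S}.
\end{equation}
\end{lem}

\begin{proof}
Property (C1) is immediate. We obtain (\ref{eqn:rec}) by grouping packings
according to which of their members, if any, contains $a$. If $a$ is a
sink of $A$ then $a\notin\fa(A\setminus\{a\})$, so none of the functions
$Z$ on the right of (\ref{eqn:rec}) depends on $x_a$. Also $a\in H(S)$ for
each $S$ in the sum, so $E_a\kappa_S=0$. This proves (C2). In the setting
of (C3), each intrinsic subset of $A\cup B$ lies within $A$ or within $B$,
so a packing of $A\cup B$ is just a pair of packings of $A$ and $B$.
\end{proof}

\section{Parameterization}\label{sec:param}

The parameterization is $p=Z_V(\kappa)$. For $S\in\I$, let $Z_S^-$ denote
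the sum (\ref{eqn:Z}) for $A=S$ with the packing $\{S\}$ left out. It
involves only the parameters of proper subsets of $S$, and
\begin{equation}\label{eqn:inv}
\kappa_S=Z_S-Z_S^-.
\end{equation}

\subsection{Relation to Other Parameterizations}

For a DAG we have $Z_V=\prod_v(1+\kappa_v)$, the usual factorization. For
a complete bidirected graph, (\ref{eqn:Z}) is a relation between moments
and cumulants, and the $\kappa_S$ with $|S|\ge2$ are the additive
interactions of \citet{streitberg90}. In general (\ref{eqn:Z}) has the
form of the partition function of a polymer system \citep{gk71}, with the
intrinsic sets as polymers.

\citet{er19} use an alternating sum in which each subset of $V$ is
assigned one preferred partition into heads. Their parameters are
conditional probabilities of $X_{H(S)}$ given $X_{T(S)}$ under the kernel
$Z_S$. Summing over all packings avoids the need for a preferred partition
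or a distinguished state. The induction over districts and sinks in the
next proof is modelled on theirs.

\subsection{Main Result}

\begin{thm}\label{thm:main}
For every CADMG and arbitrary state-spaces, a function $p>0$ belongs to
the nested Markov model if and only if $p=Z_V(\kappa)$ for some
$\kappa\in\K(V)$. This $\kappa$ is unique.
\end{thm}

\begin{proof}
We prove the same statement for $\M(R)$, $Z_R$ and $\K(R)$, where $R$ is
any reachable set.

($\Leftarrow$) If $Z_R(\kappa)>0$ then $Z_R(\kappa)\in\M(R)$, by Lemma
\ref{lem:coh} and Proposition \ref{prop:coh}.

(Uniqueness.) Suppose $Z_R(\kappa)>0$. For each intrinsic $S\subseteq R$,
Lemma \ref{lem:route} provides a route $\pi$ from $R$ to $S$, and
$Z_S=\Phi_\pi(Z_R)$ by Proposition \ref{prop:coh}. So $Z_R$ determines
each such $Z_S$. By (\ref{eqn:inv}) and induction on $|S|$, it determines
each $\kappa_S$.

($\Rightarrow$) We use induction on $|R|$, the case $R=\emptyset$ being
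trivial. Let $q\in\M(R)$. If $R$ has several districts $D_i$, then by (i)
and the induction hypothesis $q=\prod_iZ_{D_i}(\kappa^i)$ with
$\kappa^i\in\K(D_i)$. Each intrinsic subset of $R$ lies in exactly one
$D_i$, so the $\kappa^i$ together form an element $\kappa$ of $\K(R)$. By
(C3), $q=Z_R(\kappa)$.

Now suppose $R$ has one district, so that $R\in\I$. By (ii) and the
induction hypothesis, for each $h\in H(R)$ there is
$\kappa^h\in\K(R\setminus\{h\})$ with
$E_hq=Z_{R\setminus\{h\}}(\kappa^h)$. For distinct sinks $h$ and $h'$,
(C2) and Tonelli's theorem give
\[
Z_{R\setminus\{h,h'\}}(\kappa^h)=E_{\{h,h'\}}q
=Z_{R\setminus\{h,h'\}}(\kappa^{h'}).
\]
This function is positive, so by uniqueness $\kappa^h_S=\kappa^{h'}_S$ for
every intrinsic $S\subseteq R\setminus\{h,h'\}$. By Lemma \ref{lem:route},
each intrinsic $S\subsetneq R$ omits some sink $h$. We may therefore
define $\kappa_S\equiv\kappa^h_S$, and the choice of $h$ does not matter.

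These parameters determine $Z_R^-$, and we set $\kappa_R\equiv q-Z_R^-$.
This depends only on $x_{\fa(R)}$. Since $Z_R^-$ is the value of $Z_R$
when the parameter for $R$ is zero, (C2) gives
$E_hZ_R^-=Z_{R\setminus\{h\}}=E_hq$ for each $h\in H(R)$. Hence
$\kappa_R\in\K_R$ and $q=Z_R(\kappa)$.
\end{proof}

\begin{rmk}
If the graph is read causally, then $Z_S=\Phi_\pi(p)$ is the density of
$X_S$ under an intervention on the remaining variables \citep{tian02}. By
(\ref{eqn:inv}), each parameter is then a polynomial in identified
interventional densities.
\end{rmk}

\subsection{Smoothness and Variation Independence}\label{sec:vi}

To discuss smoothness we need a normed space $\B$ of functions. We
consider two settings, each with an associated exponent $m$.

\begin{enumerate}[(S1)]
\item Each $\X_v$ is the product of a finite set and a cube
$[0,1]^{d_v}$, with $d_v\ge0$, and $\mu_v$ is uniform. The joint
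state-space is then a finite disjoint union of cubes of dimension
$d=\sum_vd_v$. For a fixed $\alpha\in(0,1]$, $\B$ consists of the
functions that are $\alpha$-H\"older on each cube, with the H\"older norm.
We fix an integer $m\ge\max(1,d/\alpha)$.
\item The state-spaces are arbitrary, $\B=L^\infty(\mu)$ and $m=\infty$.
\end{enumerate}

Finite state-spaces are the case $d=0$ of (S1). In both settings $\B$ is a
Banach algebra on which each $E_v$ is bounded. The set $\B_+$ of its
elements with positive essential infimum is open, and $f\mapsto1/f$ is an
analytic map from $\B_+$ to itself. (Analytic always means real-analytic.)
Hence each $\Phi_\pi$ is an analytic map from $\B_+$ to $\B_+$. The
operator
\[
\Pi_S\equiv E_{(V\cup W)\setminus\fa(S)}\prod_{h\in H(S)}(\mathrm{Id}-E_h)
\]
is a bounded projection of $\B$ onto $\K_S\cap\B$, so
$\Theta\equiv\prod_{S\in\I}(\K_S\cap\B)$ is a Banach space.

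\begin{lem}\label{lem:K}
There is an analytic map $K:\B_+\to\Theta$ such that $K(p)=\kappa$
whenever $p=Z_V(\kappa)\in\B_+$ with $\kappa\in\K(V)$.
\end{lem}

\begin{proof}
Choose a route $\pi(S)$ from $V$ to each $S\in\I$. In increasing order of
$|S|$, define
\[
K_S(p)\equiv\Pi_S\bigl\{\Phi_{\pi(S)}(p)-Z_S^-(K(p))\bigr\}.
\]
These maps are analytic. If $p=Z_V(\kappa)$ then
$\Phi_{\pi(S)}(p)=Z_S(\kappa)$. By induction and (\ref{eqn:inv}), the
function in braces is then $\kappa_S$, which therefore lies in $\B$ and is
fixed by $\Pi_S$.
\end{proof}

The next lemma supplies a normalizing constant, defined implicitly as in
deformed exponential families \citep{naudts04}. We write $\|\cdot\|_m$ for
the norm of $L^m(\mu)$.

\begin{lem}\label{lem:lambda}
For each $\xi\in\B$ there is a unique real number $\lambda=\lambda(\xi)$
such that $\lambda+\xi\in\B_+$ and $\|1/(\lambda+\xi)\|_m=1$. The map
$\lambda(\cdot)$ is analytic under (S1). Under (S2) it is the Lipschitz
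map $\lambda(\xi)=1-\essinf\xi$.
\end{lem}

\begin{proof}
The claim for (S2) is immediate. Under (S1), let $\xi$ attain its minimum
at $x^0$. For $\lambda>-\xi(x^0)$, the function
$\varphi(\lambda,\xi)=\int(\lambda+\xi)^{-m}d\mu$ is jointly analytic, has
$\partial\varphi/\partial\lambda<0$, and tends to zero as
$\lambda\to\infty$.

We claim that $\varphi\to\infty$ as $\lambda\downarrow-\xi(x^0)$. If $d=0$
this holds because $x^0$ is an atom. Otherwise
$0\le\xi(x)-\xi(x^0)\le C|x-x^0|^\alpha$ on the cube containing $x^0$.
Since $\alpha m\ge d$, the function $|x-x^0|^{-\alpha m}$ is not
integrable on this cube, and the claim follows by monotone convergence.
Thus $\varphi=1$ has exactly one solution, which is analytic in $\xi$ by
the analytic implicit function theorem for Banach spaces.
\end{proof}

Let $\I_v$ be the collection of intrinsic sets whose largest element is
$v$, and write $\kappa^{(v)}=(\kappa_S:S\in\I_v)$. Provided that
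$Z_{V_{<v}}\in\B_+$, equation (\ref{eqn:rec}) gives
\begin{equation}\label{eqn:L}
Z_{V_{\le v}}=Z_{V_{<v}}\bigl\{1+L_v(\kappa^{(v)})\bigr\},\qquad
L_v(\delta)\equiv\sum_{S\in\I_v}\delta_S\,
\frac{Z_{V_{\le v}\setminus S}}{Z_{V_{<v}}}.
\end{equation}
The map $L_v$ is linear, and its coefficients involve only
$\kappa^{(1)},\ldots,\kappa^{(v-1)}$. They do not depend on $x_v$, and
$v\in H(S)$ for $S\in\I_v$, so $E_vL_v(\delta)=0$. Linearity in the
parameters of one vertex has been used for fitting discrete models by
\citet{dr08} and \citet{er10}. Here we use it to remove the positivity
constraint.

Given any $\eta\in\Theta$, define successively for $v=1,\ldots,n$
\begin{equation}\label{eqn:F}
\xi_v\equiv L_v(\eta^{(v)}),\qquad
\kappa^{(v)}\equiv\eta^{(v)}/\lambda(\xi_v),
\end{equation}
and set $F(\eta)\equiv Z_V(\kappa)$. In the other direction, for
$p\in\B_+$ let $k_v\equiv E_{V_{>v}}p/E_{V_{\ge v}}p$ be the conditional
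density of $X_v$ given its predecessors and $X_W$. Define
$J:\B_+\to\Theta$ by
\[
J_S(p)\equiv\|1/k_v\|_m\,K_S(p),\qquad S\in\I_v.
\]

\begin{thm}\label{thm:vi}
The map $F$ is a bijection from the whole Banach space $\Theta$ onto
$\M\cap\B_+$, and its inverse is the restriction of $J$. Both $F$ and $J$
are analytic under (S1), and both are locally Lipschitz under (S2).
\end{thm}

\begin{proof}
We first check that (\ref{eqn:F}) is well defined. Suppose that
$Z_{V_{<v}}\in\B_+$, as is the case for $v=1$, and write
$\lambda_v=\lambda(\xi_v)$. Then $\lambda_v=E_v(\lambda_v+\xi_v)>0$, and
by (\ref{eqn:L}),
\[
Z_{V_{\le v}}=Z_{V_{<v}}\,(\lambda_v+\xi_v)/\lambda_v\in\B_+.
\]
So the recursion can be continued, and $p=F(\eta)$ lies in $\B_+$. It lies
in $\M$ by Theorem \ref{thm:main}. For this $p$ we have
$k_v=(\lambda_v+\xi_v)/\lambda_v$, so $\|1/k_v\|_m=\lambda_v$. Since
$K(p)=\kappa$, it follows that $J(F(\eta))=\eta$.

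Conversely, take $p\in\M\cap\B_+$. By Theorem \ref{thm:main} and Lemma
\ref{lem:K}, $p=Z_V(\kappa)$ with $\kappa=K(p)$. Let $\eta=J(p)$ and
$c_v=\|1/k_v\|_m$. Suppose that (\ref{eqn:F}), applied to $\eta$, has
reproduced $\kappa^{(1)},\ldots,\kappa^{(v-1)}$. Then
\[
\xi_v=c_vL_v(\kappa^{(v)})=c_v(k_v-1).
\]
Hence $c_v+\xi_v=c_vk_v\in\B_+$, and the reciprocal of this function has
$L^m$ norm one. So $\lambda(\xi_v)=c_v$, and $\kappa^{(v)}$ is reproduced
as well. By induction $F(J(p))=p$.

Both maps are finite compositions of bounded linear maps, products,
reciprocals on $\B_+$, and the maps $K$, $\lambda(\cdot)$ and
$\|\cdot\|_m$. The last is analytic on $\B_+$ when $m$ is an integer, and
Lipschitz when $m=\infty$. The regularity claims therefore follow from
Lemmas \ref{lem:K} and \ref{lem:lambda}.
\end{proof}

\begin{cor}
For finite state-spaces, the positive nested Markov model is an embedded
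analytic submanifold, analytically diffeomorphic to $\mathbb R^{d(\G)}$,
where
\[
d(\G)=\sum_{S\in\I}\;\prod_{h\in H(S)}(|\X_h|-1)\prod_{t\in T(S)}|\X_t|.
\]
\end{cor}

\begin{proof}
Here $\M\subseteq\B_+$, and the summand is $\dim\K_S$. Since $J\circ F$ is
the identity, $F$ is an immersion and a homeomorphism onto its image.
\end{proof}

The dimension agrees with Corollary 5.6 of \citet{er19}. Unlike $\kappa$,
the parameter $\eta$ depends on the ordering of the vertices. However,
each $\eta_S$ is a positive scalar multiple of $\kappa_S$. Restricting
each $\kappa_S$ to a linear subspace, for example by dropping high-order
terms or using a spline basis, therefore restricts $\eta_S$ to the same
subspace. Such submodels also have variation independent parameters.

\section{Applications}\label{sec:app}

\subsection{The Tangent Space}

Let $W=\emptyset$ and let the state-spaces be arbitrary. Fix
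$p=Z_V(\kappa)\in\M$ that is bounded away from zero and infinity. By
Section \ref{sec:vi} in setting (S2), every $Z_A$ is bounded, and $Z_R$ is
bounded away from zero when $R$ is reachable.

A function $s\in L^2(p)$ is a \emph{score} if there is a path $p_t\in\M$
with $p_0=p$ such that $(\sqrt{p_t}-\sqrt p)/t\to s\sqrt p/2$ in
$L^2(\mu)$ as $t\to0$. No bounds are imposed on $p_t$ for $t\ne0$. The
\emph{tangent space} is the closed linear span of the scores
\citep[Chapter 25]{vdv98}.

For a step $\sigma$ from a reachable set $R$, let $\dot\Phi_\sigma$ be the
derivative of $\Phi_\sigma$ at $Z_R$. In the two cases of
(\ref{eqn:step}) it is
\begin{equation}\label{eqn:dstep}
\dot\Phi_\sigma u=E_au,\qquad
\dot\Phi_\sigma u=Z_D\sum_{v\in D}
\left(\frac{E_{R_{>v}}u}{Z_{R_{\le v}}}
-\frac{E_{R_{\ge v}}u}{Z_{R_{<v}}}\right).
\end{equation}
These operators are bounded on $L^1(\mu)$ and on $L^2(\mu)$, and so is
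their composition $\dot\Phi_\pi$ along a route. Let $\Theta_2$ be the
Hilbert space $\prod_{S\in\I}(\K_S\cap L^2(\mu))$. The derivative of $Z_R$
at $\kappa$ extends to the bounded operator
\[
\dot Z_R\,\delta\equiv\sum_{S\subseteq R}\delta_SZ_{R\setminus S},
\qquad\delta\in\Theta_2.
\]

\begin{thm}\label{thm:tangent}
For $s\in L^2(p)$ the following are equivalent:
\begin{enumerate}[(a)]
\item $s$ is a score;
\item $\int sp\,d\mu=0$ and, for every route $\pi$ from $V$ to a set $R$,
the function $\dot\Phi_\pi(sp)$ depends only on $x_{\fa(R)}$;
\item $s=\Lambda\delta\equiv p^{-1}\sum_{S\in\I}\delta_SZ_{V\setminus S}$
for some $\delta\in\Theta_2$.
\end{enumerate}
The operator $\Lambda:\Theta_2\to L^2(p)$ is bounded above and below. Its
range is therefore closed, and is the tangent space.
\end{thm}

\begin{proof}
Let $\pi$ be a route from a reachable set $R$ to $R'$. For bounded
$\delta$ and small $t$, Proposition \ref{prop:coh} gives
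$\Phi_\pi(Z_R(\kappa+t\delta))=Z_{R'}(\kappa+t\delta)$. Differentiating,
\begin{equation}\label{eqn:chain}
\dot\Phi_\pi\dot Z_R\,\delta=\dot Z_{R'}\,\delta.
\end{equation}
Bounded elements are dense in $\Theta_2$ (truncate and apply $\Pi_S$), so
(\ref{eqn:chain}) holds on all of $\Theta_2$. We also have
$\delta_S=\dot Z_S\delta-\sum_{S'\subsetneq S}\delta_{S'}Z_{S\setminus S'}$.
By Lemma \ref{lem:route} and induction on $|S|$, it follows that
\begin{equation}\label{eqn:recover}
\text{$(\delta_S:S\subseteq R)$ is a bounded linear function of
$\dot Z_R\,\delta\in L^2(\mu)$.}
\end{equation}
Taking $R=V$ shows that $\Lambda$ is bounded below.

(a)$\Rightarrow$(b). By the Cauchy--Schwarz inequality,
$(p_t-p)/t\to sp$ in $L^1(\mu)$, so $\int sp\,d\mu=0$. By Theorem
\ref{thm:main} and Proposition \ref{prop:coh}, $\Phi_\pi(p_t)$ is a kernel
for $R$ whenever $\pi$ is a route from $V$ to $R$. Applying Lemma
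\ref{lem:L1} at each step shows that it has derivative $\dot\Phi_\pi(sp)$
in $L^1(\mu)$. This is a limit of functions of $x_{\fa(R)}$, so is itself
such a function.

(b)$\Rightarrow$(c). For reachable $R$, call $u\in L^2(\mu)$
\emph{admissible for $R$} if $E_Ru=0$ and $\dot\Phi_\pi u$ depends only on
$x_{\fa(R')}$ for every route $\pi$ from $R$ to a set $R'$, including the
empty route. A step from $R$ to $R'$ takes such a function to one that is
admissible for $R'$. The only point to check is that
$E_D\dot\Phi_\sigma u=0$ when $\sigma$ selects a district $D$. This
follows by differentiating the identity $E_D\Phi_\sigma(q)=1$, which holds
for all $q\in\B_+$, and extending to $L^2(\mu)$ by continuity.

We show by induction on $|R|$ that each admissible $u$ has the form
$\dot Z_R\delta$. The case $R=V$, $u=sp$ then gives (c). If $R=\emptyset$
then $u=E_\emptyset u=0$.

Suppose $R$ has several districts $D_i$, selected by steps $\sigma_i$. For
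all $q\in\B_+$ we have $\prod_i\Phi_{\sigma_i}(q)=q/E_Rq$. Differentiating
at $Z_R$ in the same way, and using $E_Ru=0$, gives
\[
u=\sum_i(\dot\Phi_{\sigma_i}u)\prod_{j\ne i}Z_{D_j}.
\]
By the induction hypothesis $\dot\Phi_{\sigma_i}u=\dot Z_{D_i}\delta$,
where one $\delta$ serves for all $i$ because the $D_i$ are disjoint. Then
$u=\dot Z_R\delta$ by (C3).

Suppose instead that $R$ has one district. For each $h\in H(R)$ the
induction hypothesis gives $E_hu=\dot Z_{R\setminus\{h\}}\delta^h$. For
distinct sinks $h,h'$, (\ref{eqn:chain}) shows that
$\dot Z_{R\setminus\{h,h'\}}$ maps both $\delta^h$ and $\delta^{h'}$ to
$E_{\{h,h'\}}u$. By (\ref{eqn:recover}), they agree on intrinsic subsets
of $R\setminus\{h,h'\}$. By Lemma \ref{lem:route} they therefore define
$\delta_S$ for all intrinsic $S\subsetneq R$. Put
\[
\delta_R\equiv u-\sum_{S\subsetneq R}\delta_SZ_{R\setminus S}.
\]
This depends only on $x_{\fa(R)}$, and (\ref{eqn:chain}) gives
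$E_h\delta_R=E_hu-\dot Z_{R\setminus\{h\}}\delta^h=0$ for $h\in H(R)$.
Hence $\delta_R\in\K_R\cap L^2(\mu)$ and $u=\dot Z_R\delta$.

(c)$\Rightarrow$(a). Let
$\delta^t_S=\Pi_S(\delta_S\mathbf 1\{|\delta_S|\le|t|^{-1/4}\})$. Then
$\delta^t\to\delta$ in $\Theta_2$, and
$\|\delta^t_S\|_\infty=O(|t|^{-1/4})$. Since $Z_V$ is a polynomial,
\[
p_t\equiv Z_V(\kappa+t\delta^t)=p+t\dot Z_V\delta^t+O(|t|^{3/2})
\]
uniformly. So $p_t\to p$ uniformly, and $p_t\in\M$ for small $t$ by
Theorem \ref{thm:main}. Also $(p_t-p)/t\to sp$ in $L^2(\mu)$. Dividing by
$\sqrt{p_t}+\sqrt p$ shows that $s$ is a score.
\end{proof}

Consequently, if $\psi\in L^2(p)$ is any influence function of a pathwise
differentiable parameter, then the efficient influence function is
$\Lambda(\Lambda^*\Lambda)^{-1}\Lambda^*\psi$, and the inverse here is a
bounded operator.

Condition (b) describes the orthocomplement of the tangent space in
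$L^2(p)$. It is the closed span of the constants and the functions
$\dot\Phi_\pi^*f$, where $\pi$ is a route from $V$ to $R$, the adjoint is
taken in $L^2(\mu)$, and $E_{V\setminus\fa(R)}f=0$. These are the
gradients of the individual constraints $\int f\,\Phi_\pi(p)\,d\mu=0$, so
imposing the constraints jointly creates no further restriction on scores.

\subsection{Latent Variables with Signed Weights}

Now let each $\X_v$ be finite with at least two elements, and let $\mu_v$
have full support. Let $\mathcal L$ be a collection of subsets of $V$ such
that $v\leftrightarrow w$ if and only if some $\ell\in\mathcal L$ contains
both $v$ and $w$. Each $\ell$ is the set of children of one latent
variable. A \emph{signed representation} of $p$ is an expression
\begin{equation}\label{eqn:latent}
p=\sum_u\prod_{\ell\in\mathcal L}\rho_\ell(u_\ell)
\prod_{v\in V}f_v\bigl(x_v\,|\,x_{\pa(v)},(u_\ell)_{\ell\ni v}\bigr),
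\end{equation}
in which each $u_\ell$ ranges over a finite set, each $\rho_\ell$ is real
and sums to one, and $f_v\ge0$ with $E_vf_v=1$. If every $\rho_\ell\ge0$,
this is an ordinary latent variable model.

Part (a) below is Conjecture 1 of \citet{bh26} for positive distributions;
they show that it is enough to consider latent variables without parents.
Part (b) comes from the same construction, and recovers the equality of
dimensions due to \citet{evans18}. The use of spanning trees follows that
paper, where they serve to produce tangent directions.

\begin{thm}\label{thm:latent}
\begin{enumerate}[(a)]
\item A function $p>0$ belongs to $\M$ if and only if it has a signed
representation.
\item Each positive product distribution has a neighbourhood in $\M$ whose
elements all have representations with every $\rho_\ell\ge0$.
\end{enumerate}
\end{thm}

\begin{proof}
Given (\ref{eqn:latent}), define $Q_A$ by restricting the second product
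to $v\in A$. Properties (C1) and (C2) are immediate, and (C3) holds
because sets not joined by a bidirected edge have no latent parent in
common. So $p=Q_V\in\M$ by Proposition \ref{prop:coh}.

Conversely, let $p=Z_V(\kappa)\in\M$. It is enough to use one latent
variable $u_e$ for each bidirected edge $e$. Indeed, we can then assign
each $e$ to some $\ell\supseteq e$, and take $u_\ell$ to be the tuple of
variables assigned to $\ell$, with product weights.

For $S\in\I$, the space $\K_S$ has a basis of functions
\[
b=\mathbf 1\{x_{T(S)}=z\}\prod_{h\in H(S)}\phi_h(x_h),
\qquad E_h\phi_h=0.
\]
For each $v\in S\setminus H(S)\subseteq T(S)$, choose $\phi_v(x_v)$ with
$E_v\phi_v=0$ and $\phi_v(z_v)=1$. This is possible because $|\X_v|\ge2$.
Since $T(S)=\bigcup_{v\in S}\pa(v)$, we obtain
\[
b=\prod_{v\in S}a_v,\qquad
a_v\equiv\phi_v(x_v)\,\mathbf 1\{x_{\pa(v)}=z_{\pa(v)}\},\qquad E_va_v=0.
\]
List these basis functions, for all intrinsic sets with at least two
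elements, as $b_j=\prod_{v\in S_j}a_{jv}$ for $j=1,\ldots,M$. For such
sets write $\kappa_S=\sum_{j:S_j=S}c_jb_j$, and factorize
$c_j=\prod_{v\in S_j}c_{jv}$ with $|c_{jv}|=|c_j|^{1/|S_j|}$. Let $\tau_j$
be a tree of bidirected edges with vertex set $S_j$.

Fix $\varepsilon>0$. Let $u_e$ range over $\{0,\pm1,\ldots,\pm M\}$, with
\[
\rho_e(\pm j)=1/(2\varepsilon^2),\qquad\rho_e(0)=1-M/\varepsilon^2,
\]
and put $y_{ej}=\varepsilon(\mathbf 1\{u_e=j\}-\mathbf 1\{u_e=-j\})$.
Under the weights $\rho_e$, the functions $y_{e1},\ldots,y_{eM}$ have mean
zero and are orthonormal. Define
\[
f_v\equiv1+\kappa_{\{v\}}+\sum_{j:\,v\in S_j}c_{jv}\,a_{jv}
\prod_{e\in\tau_j:\,v\in e}y_{ej},
\]
with $\kappa_{\{v\}}=0$ if $\{v\}\notin\I$. Then $E_vf_v=1$.

Expand $\prod_vf_v$, so that each vertex chooses either $1$, or
$\kappa_{\{v\}}$, or an index $j$, and take the weighted sum over $u$. The
variable $u_e$ enters only through the two endpoints of $e$, each of which
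contributes at most one factor $y_{ej}$. A term therefore vanishes unless,
whenever a vertex chooses $j$, so do its neighbours in $\tau_j$. As
$\tau_j$ is connected, this means that each $j$ is chosen by all of $S_j$
or by no vertex. In that case the product of the $y_{ej}$ has mean one,
and each chosen index contributes $c_jb_j$. The surviving terms thus
correspond to packings of $V$, together with one basis function for each
member that is not a singleton. They sum to $Z_V(\kappa)=p$.

It remains to arrange that $f_v\ge0$. We have $1+\kappa_{\{v\}}>0$, by
Proposition \ref{prop:coh} when $\{v\}\in\I$ and trivially otherwise. Each
remaining term of $f_v$ contains at least one factor $y_{ej}$, so is
$O(\varepsilon)$. Taking $\varepsilon$ small proves (a).

For (b), Remark \ref{rmk:measure} lets us take the $\mu_v$, $v\in V$, to
be the margins of the given product distribution. That distribution is
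then $p=1$, with $\kappa=0$. Choose $\varepsilon^2=M+1$, so that every
$\rho_e\ge0$. As $p\to1$ in $\M$ we have $\kappa\to0$ by Lemma
\ref{lem:K}. Hence every $c_{jv}\to0$ and $f_v\to1$.
\end{proof}

\appendix

\section{Differentiating the Kernels}

Call a family $(f_t)$ in $L^1(\mu)$ \emph{differentiable} if
$(f_t-f_0)/t$ has a limit $\dot f$ in $L^1(\mu)$ as $t\to0$. The following
lemma requires bounds only at $t=0$.

\begin{lem}\label{lem:L1}
In the setting of Theorem \ref{thm:tangent}, let $R$ be reachable and let
$(q_t)$ be a differentiable family of kernels for $R$ with $q_0=Z_R$. For
every step $\sigma$ from $R$, the family $\Phi_\sigma(q_t)$ is
differentiable with derivative $\dot\Phi_\sigma\dot q$.
\end{lem}

\begin{proof}
Each $E_A$ is bounded on $L^1(\mu)$, which covers deletion of a sink. For
the other kind of step we use the following claim. Let $g_t>0$ be
differentiable and free of $x_v$, and let $k_t>0$ satisfy $E_vk_t=1$.
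Suppose that $g_0$ and $k_0$ are bounded away from zero and infinity. Then
$k_t$ is differentiable if and only if $g_tk_t$ is, and in that case the
product rule holds.

To see this, write
\begin{equation}\label{eqn:prod}
\frac{g_tk_t-g_0k_0}{t}=g_0\,\frac{k_t-k_0}{t}+k_t\,\frac{g_t-g_0}{t}.
\end{equation}
We have $\|k_tw\|_1=\|w\|_1$ for any $w$ that is free of $x_v$, so the
last term is bounded in $L^1(\mu)$. Either differentiability assumption
therefore implies that $k_t\to k_0$ in $L^1(\mu)$. Now
\[
\Bigl\|k_t\frac{g_t-g_0}{t}-k_0\dot g\Bigr\|_1
\le\Bigl\|\frac{g_t-g_0}{t}-\dot g\Bigr\|_1
+\int|\dot g|\,E_v|k_t-k_0|\,d\mu.
\]
The function $E_v|k_t-k_0|$ is at most 2 and tends to zero in measure, so
the right side tends to zero by dominated convergence. Thus the last term
of (\ref{eqn:prod}) converges to $k_0\dot g$. The claim follows because
$g_0$ and $1/g_0$ are bounded.

Let $\sigma$ select the district $D$, and put
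$k_{v,t}=E_{R_{>v}}q_t/E_{R_{\ge v}}q_t$. The claim with
$g_t=E_{R_{\ge v}}q_t$ shows that each $k_{v,t}$ is differentiable, with
derivative given by the quotient rule. Now apply the claim for each
$v\in D$ in increasing order, with $g_t=\prod_{w\in D_{<v}}k_{w,t}$, which
is free of $x_v$. This shows that $\prod_{v\in D}k_{v,t}$ is
differentiable, with the derivative in (\ref{eqn:dstep}).
\end{proof}

\section{Distributions with Zeros}\label{sec:zeros}

Take the graph with edges $1\to2\to3\to4$ and $2\leftrightarrow4$, and let
each $\mu_v$ be uniform on $\{-1,1\}$. Put
\[
\kappa_1=\kappa_4=0,\qquad\kappa_2=x_2,\qquad\kappa_3=x_2x_3,\qquad
\kappa_{24}=x_1x_2x_4(1+x_3).
\]
Then $Z_V=(1+x_2x_3)\{1+x_2+x_1x_2x_4(1+x_3)\}$ is the density of the law
under which $X_2=X_3=1$ and $X_4=X_1$ is uniform.

Suppose that the mass function of this law equals
$r_1(x_1)\,r_3(x_3\,|\,x_2)\,r_{24}(x_2,x_4\,|\,x_1,x_3)$ for non-negative
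probability kernels. Its two atoms have mass $1/2$, which forces
$r_1\equiv1/2$ and $r_{24}(1,x_1\,|\,x_1,1)=1$. The $X_4$-margin of
$r_{24}$ then depends on $x_1$, contrary to (ii). So this law has no
recursive factorization, and $p>0$ cannot be weakened to $p\ge0$ in
Theorem \ref{thm:main}.

The same law has the parametric form of \citet[Definition 5.1]{er19}. With
our state $1$ as their state $0$, take $q_1=q_4=1/2$, $q_2=1$,
$q_3(x_2)=\mathbf 1\{x_2=1\}$ and $q_{24}(x_1,x_3)=\{2+x_1(1+x_3)\}/4$.
Their Theorem 5.4 is stated without a positivity assumption, but the
example shows that its implication from the parametric form to recursive
factorization also needs one, or else a requirement that the factors be
non-negative.

\end{document}
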